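# Metaplectic Theta Functions and Homological TQFTs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, as Frobenius traces, the Fourier coefficients of the theta function on the $n$-fold cover of $\mathrm{SL}_2$ over a function field, for every $n$ and every genus. Each coefficient is the trace on a single pure cohomology group, whose dimension is given by the Verlinde formula for $\mathfrak{sl}_2$ at level $n-2$. Over $\mathbb F_q(T)$ the monodromy of these groups is the Reshetikhin–Turaev representation. This gives a Sato–Tate law for $n=5$ and $n\ge7$, which excludes a formula as a product of Gauss sums. For $n=6$ it gives an exact formula involving $3$-torsion in class groups of quadratic extensions. The main tool is the space of small cycles in the Heisenberg homology of configuration spaces.

## 1. Introduction

The Fourier coefficients of Jacobi's theta function can be written down at sight. Kubota [Ku] constructed analogues of this function on $n$-fold covers of $\mathrm{SL}_2$ as residues of Eisenstein series, and Patterson [Pa1] showed that for $n=3$ the coefficients are cubic Gauss sums. For $n\ge4$ the Hecke relations no longer determine the coefficients [De1, KP], and finding them has been an open problem since.

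For $n=4$ there is a conjecture of Eckhardt and Patterson [EP]. For $n=6$ there is a conjecture of Chinta, Friedberg and Hoffstein about the coefficients at squares [CFH], and there is numerical work [BH]. Versions of these two conjectures were proved over $\mathbb F_q(T)$ in [Ho, CFH], and Patterson [Pa2] computed coefficients of small degree over that field. For $n=5$ and $n\ge7$ we know of no conjectural formula.

In quantum topology, Blanchet, Palmer and Shaukat [BPS] studied the homology of surface configuration spaces with Heisenberg coefficients. De Renzi and Martel [DM] related its subspace of *small cycles*, the image of ordinary homology in Borel–Moore homology, to quantum $\mathfrak{sl}_2$. Andreev [An] made small cycles the state spaces of a TQFT. His construction rests on the fact that, at a root of unity of order $n$, an arc in a small cycle carries at most $n-1$ points. A handle then acts by inserting exactly $n-1$ points.

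We apply this idea to theta functions. Gauss sums of order $n$ on a curve are Frobenius traces of a Heisenberg local system, and small cycles compute the cohomology of its intermediate extension. The bound on arc labels makes the boundary insertion operator $F$ satisfy $F^n=0$. The theta coefficients come from the Jordan blocks of $F$ of size less than $n$. Monoidality of the state spaces lets us locate these blocks one handle at a time.

Fix $n\ge2$ and a prime power $q\equiv1 \pmod{2n}$. Fix a character $\chi$ of $\mathbb F_q^\times$ of order $n$ and a nontrivial additive character $\psi$. Let $X/\mathbb F_q$ be a smooth projective geometrically connected curve of genus $g$, with a rational point $\infty$ and a local parameter $t$ there. Put $X^\circ=X\setminus\infty$ and $A=\mathcal O(X^\circ)$. An element $c\in A$ is *monic of degree $m$* if $c=t^{-m}+\cdots$.

Let $\omega\neq0$ be a regular differential on $X^\circ$. For a place $v$ of $X^\circ$, write $k_v$ for the residue field, $q_v$ for its size and $\varpi$ for a uniformizer, and put $\chi_v=\chi\circ\mathrm{Nm}$. Define

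$$g_v(\omega,c)=\sum_{a\in(\mathcal O_v/c)^\times}\chi_v(a)^{v(c)}\,\psi\big(\mathrm{Tr}\,\mathrm{Res}_v(a\omega/c)\big),\qquad b_v(\omega,c)=\sum_{0\le i\le v(c)/n}q_v^{(n-1)i}g_v(\omega,c\varpi^{-ni}).$$

Then $\prod_vg_v$ is the usual Gauss sum modulo $c$, and $b=\prod_vb_v$ includes the normalizing zeta factor. Put

$$B_m(\omega)=\sum_{c\text{ monic of degree }m}b(\omega,c).$$

By the theory of Eisenstein series ([KP, §II.3], [Ho]; see also Remark 4.4), the sequence $q^{-m(1+1/n)}B_m(\omega)$ has period $n$ for large $m$. Up to normalization, its $n$ values are the $\omega$-th Fourier coefficients of the theta function. The problem is therefore to find $B_m(\omega)$ for large $m$. Our proofs do not use the automorphic interpretation.

Let $x_1,\dots,x_d$ be the geometric zeros of $\omega$ on $X^\circ$, of orders $\lambda_1,\dots,\lambda_d$. The Hecke relations reduce the problem to the case $\lambda_i\le n-2$, which we assume throughout. Put

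$$\Lambda=\sum_i\lambda_i,\qquad C=\frac\Lambda2+g(n-1),\qquad \nu=2m-2C-1,\qquad w_m=m+\Big\lceil\frac\nu n\Big\rceil-g .$$

If $n\nmid\nu$, define $\lambda_\infty\in\{0,\dots,n-2\}$ by $\lambda_\infty+1\equiv\pm\nu\pmod{2n}$. Recall the Verlinde numbers

$$V_g(\mu_1,\dots,\mu_k)=\Big(\frac n2\Big)^{g-1}\sum_{a=1}^{n-1}\Big(\sin\frac{\pi a}n\Big)^{2-2g-k}\prod_{i=1}^k\sin\frac{\pi a(\mu_i+1)}n .$$

*Main results.* The first result holds in every genus.

**Theorem A.** *Let $m$ be large in terms of $n,g,\Lambda$. If $n\mid\nu$, then $B_m(\omega)=0$. Otherwise*

$$B_m(\omega)=(-1)^{w_m}\tau^m\,\mathrm{tr}\big(\mathrm{Frob}\mid\mathcal V_m(\omega)\big),$$

*where $\tau$ is the Gauss sum of $\chi$ and $\mathcal V_m(\omega)$ is the cohomology group defined in (2.2). This group is pure of weight $w_m$, and*

$$\dim\mathcal V_m(\omega)=(n/2)^g\,V_g(\lambda_1,\dots,\lambda_d,\lambda_\infty).$$

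Put $\theta_m(\omega)=q^{-(m+w_m)/2}B_m(\omega)$. If $\omega$ has simple zeros, Theorem A gives

$$|\theta_m(\omega)|\ll_{n,g}\big(2\cos(\pi/n)\big)^{d}.$$

In terms of the norm $q^d$, the exponent is $\log(2\cos(\pi/n))/\log q$. This is below the convexity exponent $1/4$ for every admissible $q$, and it tends to the Ramanujan exponent $0$ as $q\to\infty$.

For $X=\mathbb P^1$ we take $t=1/T$ and identify a monic polynomial $r$ with $r\,dT$.

**Theorem B.** *Let $X=\mathbb P^1$, with $m$ large and $n\nmid\nu$. The groups $\mathcal V_m(r)$ form a lisse sheaf on the space of monic $r$ with root multiplicities $\lambda_1,\dots,\lambda_d$. This sheaf lifts to characteristic zero with the same geometric monodromy group. There, up to a character, it is the Reshetikhin–Turaev representation of the colored braid group with colors $(\lambda_1,\dots,\lambda_d,\lambda_\infty)$, at a quantum parameter whose square has order $n$.*

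Over extensions of $\mathbb F_q$ we compose $\chi$ and $\psi$ with the norm and the trace.

**Theorem C.** *Let $X=\mathbb P^1$ and $d\ge5$.*

1. *Let $n=5$ or $n\ge7$, and fix a large $m$ with $R=V_0(1,\dots,1,\lambda_\infty)>0$. Let $r$ run over the monic irreducible polynomials of degree $d$ over $\mathbb F_{q^f}$. As $f\to\infty$, the distribution of $|\theta_m(r)|$ converges to that of $|\mathrm{tr}\,U|$, where $U$ is Haar distributed in $\mathrm{SU}(R)$.*

2. *Let $n=6$, and let $r$ be monic and squarefree of odd degree $d$. Choose large $m,m'$ with $\lambda_\infty=1$ and $\lambda_\infty=3$ respectively. Then*
$$|\theta_m(r)|^2+|\theta_{m'}(r)|^2=\tfrac12\big(h_3(r)+h_3(\eta r)\big).$$
*Here $\eta\in\mathbb F_q^\times$ is a nonsquare, and $h_3(r)$ is the order of the $3$-torsion subgroup of the class group of $\mathbb F_q[T,\sqrt r]$.*

The absolute value of a product of Gauss sums is a power of $\sqrt q$. Thus, when $R\ge2$, part (1) rules out any such formula for a fixed power of the coefficients at primes.

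*Earlier work.* Several ingredients have precedents.

- In genus zero, Proposition 3.3 goes back to Bezrukavnikov, Finkelberg and Schechtman [BFS], who also considered Heisenberg local systems on curves. Our proof adapts arguments for the plane from [ETW, KS].
- Intersection complexes were related to metaplectic Eisenstein series and quantum groups by Gaitsgory [Ga] and Lysenko [Ly], and to series of Gauss sums over $\mathbb F_q[T]$ by Sawin [Sa]. Lysenko also constructed theta sheaves for $\mathbb P^1$. The induction in Proposition 4.3 is Sawin's.
- Genus zero conformal blocks are known to be motivic; see [BFM].

To our knowledge, the identification of the theta coefficients in Theorems A and B, and its consequences in Theorem C, are new.

Section 2 collects preliminaries. Section 3 treats small cycles and intersection cohomology over $\mathbb C$. Theorem A is proved in Section 4, and Theorems B and C in Section 5. An elementary computation is deferred to the Appendix.

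## 2. Preliminaries

### 2.1. Notation

- We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$, where $\ell\nmid q$. Traces on complexes are alternating sums.
- $\mathrm{IC}(L)$ is the intermediate extension, shifted so that it restricts to $L$ in degree $0$.
- We write $[k]_u=1+u+\dots+u^{k-1}$ and $\tau(\chi^k)=\sum_{a\ne0}\chi(a)^k\psi(a)$.

### 2.2. Local factors

Let $k=v(c)$ and $\lambda=v(\omega)\le n-2$. Let $\varepsilon_v\in k_v^\times$ be the ratio of the leading coefficients of $c$ and $\omega/d\varpi$. By orthogonality of characters, $g_v(\omega,c)$ vanishes unless $k=0$ or $k=\lambda+1$. Evaluating these two cases gives

$$b_v(\omega,c)=\chi_v(\varepsilon_v)^k\,\gamma_{k,\lambda}(k_v),\qquad\sum_k\gamma_{k,\lambda}(\mathbb F_q)u^k=\frac{1+q^\lambda\tau(\chi^{\lambda+1})u^{\lambda+1}}{1-q^{n-1}u^n}.\tag{2.1}$$

### 2.3. The sheaf of Gauss sums

Let $J$ be the Jacobian of $X$, with line bundles rigidified at $\infty$. Put

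$$Y_m=\{(D,\mathfrak d)\in\mathrm{Sym}^mX^\circ\times J:\ \mathcal O(D)\simeq\mathfrak d^{n}(m\infty)\},\qquad p:Y_m\to J .$$

This is a finite étale cover of $\mathrm{Sym}^mX^\circ$. Each point determines a unique monic section $c$ of $\mathfrak d^n(m\infty)$ with divisor $D$. For $m\ge2g$ the fibers of $p$ are affine spaces, and $p^{-1}(0)$ is the space of monic $c\in A$ of degree $m$.

Consider the open set where $D$ is reduced and avoids the $x_i$. There

$$\delta=\prod_{x\in D}\frac{dc}{\omega}(x)$$

is a nowhere vanishing section of the $n$-th power of the line bundle $\bigotimes_{x\in D}\mathfrak d_x$. Its $n$-th roots define a Kummer sheaf $\chi(\delta)$. Let $\mathrm{sgn}$ be the sign local system of the points of $D$, and set

$$\mathcal I_m=\mathrm{IC}(\mathrm{sgn}\otimes\chi(\delta)),\qquad\mathcal V_m(\omega)=H_c^{w_m}\big(p^{-1}(0)_{\overline{\mathbb F}_q},\mathcal I_m\big).\tag{2.2}$$

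The same definitions apply over $\mathbb C$. They also apply if $\omega$ takes values in the $n$-th power of a line bundle $\mathcal N$ of degree zero, with $\mathfrak d_x$ replaced by $(\mathfrak d\otimes\mathcal N^{-1})_x$ in the definition of $\chi(\delta)$.

### 2.4. Jordan blocks

Let $\mathfrak u=\mathbb C[F]/(F^n)$, with $\deg F=1$. Every finite-dimensional graded $\mathfrak u$-module is a sum of *blocks*. A block of size $s\le n$ occupies degrees $a,\dots,a+s-1$, and its *center* is $a+(s-1)/2$. It is free exactly when $s=n$.

For $s<n$, the minimal resolution has differentials $F^s$ and $F^{n-s}$ alternately. Hence each $\mathrm{Tor}_j^{\mathfrak u}(-,\mathbb C)$ is a line, in degree

$$a+ni\quad(j=2i),\qquad a+s+ni\quad(j=2i+1).\tag{2.3}$$

Suppose the center is $C+en/2$ with $e\in\mathbb Z$, and the degree in (2.3) equals $m$. Then $\nu=n(2i+e)\mp s$, so

$$n\nmid\nu,\qquad j=\lceil\nu/n\rceil-e.\tag{2.4}$$

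Let $\zeta$ be a primitive $n$-th root of unity, and let $F$ act on a tensor product by $F\otimes1+\kappa\zeta^{\deg}\otimes F$, with $\kappa\ne0$. We use two consequences of the Clebsch–Gordan rule at a root of unity [Ci]:

- the product of a free module with any module is free;
- the non-free blocks in a product of two blocks are centered at the sum of the two centers.

## 3. Heisenberg homology

In this section we work over $\mathbb C$. Let $\Sigma$ be the complement in $X$ of a small open disc around $\infty$. Split its boundary into two arcs $\partial_-$ and $\partial_+$. All configuration spaces avoid the marked points $x_i$. If the twist $\mathcal N$ is present, we trivialize it smoothly.

### 3.1. Heisenberg local systems

Making the half-twist $\sigma$ central in the surface braid group gives the Heisenberg group [BPS], [An, §3.1]. It is generated by $\sigma$, by central loops around the $x_i$, and by elements $\mathsf a_i,\mathsf b_i$ that move one point along symplectic curves $\alpha_i,\beta_i$. The only nontrivial commutators of generators are $[\mathsf a_i,\mathsf b_i]=\sigma^{-2}$.

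A module $M$ defines local systems on the configuration spaces of any number of points. We call $M$ *admissible* if, for some primitive $n$-th root of unity $\zeta$, the element $\sigma$ acts by $-\zeta$ and the loop around $x_i$ acts by $\zeta^{-\lambda_i}$.

**Lemma 3.1.** *The direct image of $\mathrm{sgn}\otimes\chi(\delta)$ on the configuration space is given by an admissible module with finite monodromy, on which $\mathsf a_i^n=\mathsf b_i^n=1$. The same holds for its dual.*

*Proof.* The $n$-th roots of $c$ form a $\mu_n$-cover of $X^\circ\setminus D$. This cover has the standard generator as monodromy at each point of $D$, and it is trivialized along a tangent direction at $\infty$. The fiber of $Y_m$ over $D$ is the set of such covers. An $n$-th root of $\delta$ is a product, over $x\in D$, of points of the cover above the tangent vector dual to $\omega(x)$.

A half-twist and a small loop around $x_i$ both preserve the cover. They make $\delta$ wind $1$ and $-\lambda_i$ times respectively. This proves admissibility.

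Pushing a point along $\alpha_i$ is a product of two opposite Dehn twists. Their $n$-th powers lift to every $\mu_n$-cover with support above the two annuli. During $n$ such pushes the tangent vector makes a multiple of $n$ full turns. Hence $\mathsf a_i^n$ fixes both the cover and the root of $\delta$, and likewise for $\mathsf b_i^n$. Finiteness of the monodromy is clear. ∎

### 3.2. Small cycles

Let $M$ be admissible, and let $\mathrm{Conf}_k^-$ be the set of configurations meeting $\partial_-$. Put

$$Z=\bigoplus_k\mathrm{Im}\big[H_k(\mathrm{Conf}_k,\mathrm{Conf}_k^-;M)\to H_k^{BM}(\mathrm{Conf}_k,\mathrm{Conf}_k^-;M)\big].$$

We use the following parts of the arc calculus of [BPS, DM, Ma, An]. They do not depend on the parity of $n$.

**(a) Compression.** For any local system, the relative Borel–Moore homology is that of the configurations on a system of disjoint open arcs [Bi, Lemma 3.1], [BPS, Theorem 11]. The arcs are the $\alpha_i$, the $\beta_i$, and one arc to each marked point. These configurations form a disjoint union of open $k$-cells, so the homology is concentrated in degree $k$. The same argument applies to strips and to disjoint unions. By duality, ordinary homology has a basis of families of parallel arcs, with one point on each arc.

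**(b) Fusion.** A family of $k$ parallel arcs maps to $[k]_\zeta!$ times one arc with $k$ points, up to a unit. For $k$ nested loops around $x_i$ there is a further factor $\prod_{j<k}(1-\zeta^{j-\lambda_i})$. Thus $Z$ is a sum of copies of $M$ indexed by labels

$$0\le a_i,b_i\le n-1,\qquad0\le k_i\le\lambda_i .$$

In particular $Z$ lies in degrees $0,\dots,2C$.

**(c) Insertion.** Inserting $k$ points along $\partial_+$ defines operators $F^{(k)}$ on Borel–Moore homology, with $F^k=[k]_\zeta!\,F^{(k)}$ up to a unit. The operator $F=F^{(1)}$ preserves $Z$ and makes it a graded $\mathfrak u$-module. For a disc with one marked point, $F$ adds a nested loop. In that case $Z$ is one block of size $\lambda_i+1$ and center $\lambda_i/2$.

**(d) Monoidality.** For a boundary connected sum with coefficients $M_1\otimes M_2$, the cross product identifies $Z$ with $Z_1\otimes Z_2$, as one sees from the bases. Cutting the inserted arc in two gives $F=F\otimes1+\kappa\zeta^{\pm\deg}\otimes F$ with $\kappa\neq0$.

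**(e) Commutator.** Let $\Sigma$ have genus one and no marked points. Taking the boundary at $\partial_-$ gives an operator $E$ of degree $-1$. After rescaling by a constant,

$$EF-FE=\zeta^{k+1}-\zeta^{-k-1}\quad\text{in degree }k$$

by [DM, Theorem 2.20]. The operator $E$ only lowers labels, so it preserves $Z$.

**Proposition 3.2.** *Let $M$ be admissible.*

1. *If some $\mathsf a_i^n$ or $\mathsf b_i^n$ acts by a scalar different from $1$, then $Z$ is free over $\mathfrak u$.*
2. *If $M$ is semisimple, every non-free block of $Z$ has center $C+en/2$ for an integer $e$ with $|e|\le g$.*

*Proof.* (1) Suppose $\mathsf b_i^n\ne1$. The other case is symmetric. Push the inserted arc onto the arcs of a basis cycle, and cut it wherever it meets $\partial_-$. This writes $F$ as a sum of terms, each raising one label by one.

Exactly two terms raise $a_i$, one on each side of $\alpha_i$, and they have opposite orientations. Their coefficient transports differ by a braid $h$ of homology class $\pm\beta_i$. Reordering the arcs contributes $\mathrm{sgn}(h)$. In the Heisenberg group $h=\sigma^k\mathsf b_i^{\pm1}$, up to loops around marked points, and $\mathrm{sgn}(h)=(-1)^k$. So the sum of the two terms is an invertible operator times $1-\zeta^{k'}\mathsf b_i^{\pm1}$ for some $k'$. This is invertible by hypothesis.

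Filter $Z$ by the sum of the other labels. On the associated graded module, $F$ maps label $a_i$ isomorphically to label $a_i+1$ for $a_i<n-1$. That module is free, and hence so is $Z$.

(2) First consider one handle without marked points. Let $v$, of degree $a$, generate a block of size $s<n$ that is a direct summand. By (e),

$$0=EF^sv=F^sEv+[s]_\zeta\,(\zeta^{a+1}-\zeta^{-a-s})\,F^{s-1}v .$$

Since $F^{s-1}v\notin F^sZ$, we get $n\mid2a+s+1$. The center $z$ therefore satisfies $n\mid2z+2$. By (b) we also have $0\le z\le2n-2$. Hence $z=n-1+en/2$ with $e\in\{-1,0,1\}$.

In general, $M$ is a sum of tensor products of modules for the individual handles. The claim follows from (c), (d) and Section 2.4. ∎

### 3.3. Intersection cohomology of symmetric powers

**Proposition 3.3.** *For admissible $M$ there is an isomorphism*

$$H_c^{m+j}\big(\mathrm{Sym}^mX^\circ,\mathrm{IC}(M^\vee)\big)^\vee\simeq\mathrm{Tor}_j^{\mathfrak u}(Z,\mathbb C)_m .$$

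*For $g=0$ it commutes with the action of the colored braid group of the marked points.*

*Proof.* Stratify $\mathrm{Sym}^mX^\circ$ by the multiplicities of a divisor at and away from the marked points. A stratum $S$ is a space of colored configurations of $d_S$ points. All complexes below are constructible for this stratification, so we may replace $X^\circ$ by the interior of $\Sigma$.

*Step 1. A filtration.* Write this interior as $\Sigma^\flat\cup(\mathbb R\times(0,\infty))$. Here $\Sigma^\flat$ is a copy of $\Sigma\setminus\partial_-$ containing the marked points, with $\partial_+=\mathbb R\times\{0\}$. Filter divisors by the number $k$ of distinct positive heights that they occupy. The $k$-th layer is the disjoint union of the spaces $T_{\mathbf m}\times\mathbb R^k$, where

$$T_{\mathbf m}=\mathrm{Sym}^{m_0}\Sigma^\flat\times\prod_{i=1}^k\mathrm{Sym}^{m_i}(\mathbb R\times\{i\}),\qquad m_1,\dots,m_k>0,\quad\sum m_i=m .$$

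Changes of height are realized by isotopies fixing the marked points. Thus $H_c^*(K)$ is computed by a spectral sequence with terms $\Phi_{\mathbf m}(K)[-k]$, where $\Phi_{\mathbf m}(K)=R\Gamma_c(T_{\mathbf m},K)$.

*Step 2. The functor $\Phi_{\mathbf m}$ is perverse $t$-exact.* The category ${}^pD^{\le0}$ is generated under extensions by the complexes $j_{S!}L[d_S+i]$ with $i\ge0$. Similarly ${}^pD^{\ge0}$ is generated by the $Rj_{S*}L[d_S-i]$. It suffices to show that $\Phi_{\mathbf m}(j_{S!}L)$ and $\Phi_{\mathbf m}(Rj_{S*}L)$ are concentrated in degree $d_S$.

The first complex is $R\Gamma_c(S\cap T_{\mathbf m},L)$. Its concentration is (a), applied after pushing $L$ forward to uncolored configurations.

For the second, let $N$ be the closure in $\Sigma$ of the union of $\Sigma^\flat$ and the $k$ lines. Choose open regular neighborhoods $O$ of $N$ and $O_-\subset O$ of $N\cap\partial\Sigma$ in $X^\circ$. Such neighborhoods are cofinal and mutually isotopic. Hence $\Phi_{\mathbf m}(Rj_{S*}L)$ is the ordinary cohomology of the corresponding colored configurations in $O$, relative to those meeting $O_-$.

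By Poincaré–Lefschetz duality, its degree $i$ part is the Borel–Moore homology in degree $2d_S-i$ of configurations in $O\setminus O_-$. This surface consists of a copy of $\Sigma^\flat$ and $k$ strips, so (a) applies again.

*Step 3. The bar complex.* By Step 2, for perverse $K$ the spectral sequence is a single complex, and it is an exact functor of $K$. Let $j$ be the inclusion of the open stratum.

For $K=j_!M^\vee[m]$, the dual complex has terms

$$H^{BM}_{m_0}\otimes F^{(m_1)}\otimes\dots\otimes F^{(m_k)} .$$

Its differential merges two adjacent lines, or moves the lowest line onto $\partial_+$. It is therefore the normalized bar complex of the divided power algebra acting on Borel–Moore homology.

For $K=Rj_*M^\vee[m]$, Step 2 identifies the dual terms with the corresponding ordinary homology groups. The map $j_!\to Rj_*$ is dual to the comparison map from ordinary to Borel–Moore homology.

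The intermediate extension is the perverse image of $j_!\to Rj_*$. By exactness, its dual complex is the subcomplex of small cycles. By (b), this subcomplex is $\bigoplus_kZ\otimes\mathfrak u_{>0}^{\otimes k}$, the normalized bar complex computing $\mathrm{Tor}^{\mathfrak u}(Z,\mathbb C)$.

Braids act by diffeomorphisms supported in $\Sigma^\flat$, and these commute with the whole construction. ∎

**Corollary 3.4.** *Let $m>2C$. Then $Rp_!\mathcal I_m$ is concentrated in degree $w_m$, where it is an iterated extension of constant sheaves on $J$. It vanishes if $n\mid\nu$.*

*Proof.* Put $K=Rp_!\mathcal I_m$. A nontrivial rank one local system on $J$ has the form $[n]^*\mathcal E$ with $\mathcal E^n\ne1$. Twisting $K$ by it multiplies $\mathsf a_i,\mathsf b_i$ by the values of $\mathcal E^{\pm1}$.

By Lemma 3.1 and Proposition 3.2(1), the resulting module $Z$ is free. It vanishes in degree $m>2C$. Proposition 3.3 then gives $H^*(J,K\otimes[n]^*\mathcal E)=0$.

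The Fourier–Mukai transform of Laumon and Rothstein [La, Ro] is a derived equivalence between coherent $\mathcal D$-modules on $J$ and coherent sheaves on the moduli space of rank one connections. The fibers of a transform are the twisted cohomology groups. So the transform of $K$ is supported at the trivial connection, and $K$ is an iterated extension of shifted constant sheaves.

Suppose $K\neq0$, and let $a\le b$ be the extreme degrees of its cohomology sheaves. A nonzero unipotent local system has nonzero invariants and coinvariants. Hence $H^a(J,K)$ and $H^{b+2g}(J,K)$ are nonzero.

On the other hand, Propositions 3.2(2) and 3.3 together with (2.4) show that $H^*(J,K)$ lies in degrees $w_m,\dots,w_m+2g$, and vanishes if $n\mid\nu$. Therefore $n\nmid\nu$ and $a=b=w_m$. ∎

## 4. Theta coefficients as Frobenius traces

### 4.1. Specialization

**Lemma 4.1.** *The complex $Rp_!\mathcal I_m$ lifts to a universally locally acyclic complex over $W=W(\overline{\mathbb F}_q)$, whose generic fiber is given by the same construction. In particular, Corollary 3.4 holds over $\overline{\mathbb F}_q$. For $g=0$ the lift exists over the space of positions of the marked points.*

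*Proof.* Lift $X$, $\infty$, $t$ and the $x_i$ to $W$. The bundle $\Omega_X(-\sum\lambda_ix_i+(\Lambda-2g+2)\infty)$ is trivial on the special fiber. Since $[n]$ is étale on $J$, this bundle equals $\mathcal N^{-n}$ for a lift $\mathcal N$ of the trivial bundle. So $\omega$ lifts with values in $\mathcal N^n$ and with the same zero orders.

Order the points of $D$, and blow up the loci where they collide with each other, with the $x_i$ or with $\infty$. This gives a smooth proper model with relative normal crossing boundary, along which our local system is tame. Its extensions by $j_!$ and by $Rj_*$, followed by extension by zero at $\infty$, are therefore universally locally acyclic and commute with base change. These properties pass to proper direct images and to direct summands, hence to the unordered space.

Over a regular connected base, the image of a map of universally locally acyclic relatively perverse sheaves is again of this kind, and its formation commutes with restriction to fibers [HS, Theorem 1.10]. This lifts $\mathcal I_m$, extended by zero at $\infty$. We then take the proper direct image to $J$.

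The special fiber is the complex of nearby cycles of the generic fiber. On the smooth scheme $J$, nearby cycles of constant sheaves are constant. ∎

### 4.2. The trace function

Let $S_{k,\lambda}$ be the stalk of $\mathcal I_k$ at $c=T^k$, for $X=\mathbb P^1$ and $\omega=T^\lambda dT$.

**Lemma 4.2.** *The stalk $S_{k,\lambda}$ vanishes unless $k=ni$ or $k=ni+\lambda+1$. In these cases it is a line in degree $k-j$, where $j=2i$ or $j=2i+1$ respectively.*

*Proof.* Scaling the roots contracts $\mathbb A^k$ to $T^k$, and $\mathcal I_k$ is equivariant for a power of this action. Hence $S_{k,\lambda}=R\Gamma(\mathbb A^k,\mathcal I_k)$. This is Poincaré dual to the compactly supported cohomology for $\chi^{-1}$. By (c), the module $Z$ is one block of size $\lambda+1$ starting in degree $0$. Apply Lemma 4.1, Proposition 3.3 and (2.3). ∎

**Proposition 4.3.** *For monic $c\in A$ of degree $m$,*
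$$b(\omega,c)=\tau^m\,\mathrm{tr}(\mathrm{Frob}\mid\mathcal I_{m,c}).$$

*Proof.* Let $\sum m_vv$ be the divisor of $c$ on $X^\circ$. Near $c$, the space $Y_m$ is étale locally $\prod_v\mathrm{Res}_{k_v/\mathbb F_q}\mathrm{Sym}^{m_v}\mathbb A^1$. The section $\delta$ is the product of the norms of the model sections, times a unit whose value at $c$ is $\prod_v\mathrm{Nm}(\varepsilon_v)^{m_v}$.

Frobenius permutes the clusters of points above $v$ cyclically, which contributes $(-1)^{(\deg v-1)m_v}$ to $\mathrm{sgn}$. By Hasse–Davenport, the Gauss sum over $k_v$ is $\tau_v=(-1)^{\deg v-1}\tau^{\deg v}$. Since intermediate extension commutes with exterior products,

$$\tau^m\,\mathrm{tr}(\mathrm{Frob}\mid\mathcal I_{m,c})=\prod_v\chi_v(\varepsilon_v)^{m_v}\,\tau_v^{m_v}\,\mathrm{tr}(\mathrm{Frob}_{k_v}\mid S_{m_v,v(\omega)}).$$

By (2.1), it remains to prove the following over every finite extension of $\mathbb F_q$:

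$$\tau^k\,\mathrm{tr}(\mathrm{Frob}\mid S_{k,\lambda})=\gamma_{k,\lambda}.\tag{4.1}$$

This is clear for $k=0$ and for $(k,\lambda)=(1,0)$. By Lemma 4.2, both sides vanish if $k\not\equiv0,\lambda+1\pmod n$.

These cases already prove the proposition for $\omega=T^\lambda dT$ in degrees $1\le m\le\lambda$. In those degrees the cohomology vanishes by (2.3), so $B_m(T^\lambda)=0$. Lemma 7.1 now gives

$$\sum_mB_m(T^\lambda)u^m=\frac{1+q^{\lambda+1}\tau(\chi^{\lambda+1})u^{\lambda+1}}{1-q^{n+1}u^n}.$$

That is, $B_k(T^\lambda)=q^j\gamma_{k,\lambda}$, with $j$ as in Lemma 4.2.

For the remaining cases we use induction on $k$, treating $\lambda=0$ first for each $k$. For $\omega=T^\lambda dT$, the proposition is then known at all but $e$ monic polynomials of degree $k$. If $\lambda=0$, the exceptions are the $(T-a)^k$ and $e=q$. Otherwise the exception is $T^k$ and $e=1$. In both cases $e<q^j$.

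Let $\alpha$ and $\alpha'$ be the Frobenius eigenvalues on $S_{k,\lambda}$ for $\chi$ and $\chi^{-1}$. By purity of intermediate extensions [BBD], we have $|\alpha|,|\alpha'|\le q^{(k-j)/2}$. By duality, the eigenvalue on $H_c^{k+j}(\mathbb A^k,\mathcal I_k)$ is $q^k/\alpha'$.

By (2.1) and Hasse–Davenport, the value of $\gamma_{k,\lambda}/\tau^k$ over $\mathbb F_{q^f}$ is $(-1)^{k-j}\alpha_0^f$, where $|\alpha_0|=q^{(k-j)/2}$. Summing over the non-exceptional polynomials in two ways gives

$$(q^k/\alpha')^f-(e\alpha)^f=(q^j\alpha_0)^f-(e\alpha_0)^f\qquad\text{for all }f\ge1 .$$

Both $q^k/\alpha'$ and $q^j\alpha_0$ are larger in absolute value than $e\alpha$ and $e\alpha_0$. Distinct geometric progressions are linearly independent, so $\alpha=\alpha_0$. This proves (4.1). ∎

### 4.3. Proof of Theorem A

The trace formula and the vanishing for $n\mid\nu$ follow from Proposition 4.3, Corollary 3.4, Lemma 4.1 and the Grothendieck–Lefschetz formula. Assume now that $n\nmid\nu$.

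*Purity.* Extend $Y_m$ to the étale cover $\overline Y_m$ of $\mathrm{Sym}^mX$. Let $\bar p:\overline Y_m\to J$ be the projection and $\overline{\mathcal I}_m$ the intermediate extension.

Let one point of $D$ tend to $\infty$. Then $1/\omega$ contributes $\Lambda-2g+2$ to the order of $\delta$. The twist by $m\infty$ and the monic normalization each contribute $-m$. So $\infty$ behaves as a marked point of order $\lambda'\in\{0,\dots,n-2\}$, where

$$\lambda'+1\equiv2m+2g-1-\Lambda\equiv\nu\pmod n .$$

The locus where $D$ has multiplicity $k\ge1$ at $\infty$ is $Y_{m-k}$. On it, $\overline{\mathcal I}_m$ is $\mathcal I_{m-k}\otimes S_{k,\lambda'}$, up to a tame rank one local system. Such a local system is geometrically constant on the fibers of $p$, which are affine spaces.

If $m-k>2C$, Corollary 3.4 and Lemma 4.2 show that this locus contributes to $R\bar p_*\overline{\mathcal I}_m$ only in degree

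$$w_{m-k}+k-j=w_m-j-\Big(\Big\lceil\frac\nu n\Big\rceil-\Big\lceil\frac{\nu-2k}n\Big\rceil\Big).$$

This is at most $w_m-2$. That is clear if $j\ge2$. If $j=1$, then $k=\lambda'+1\equiv\nu\pmod n$, and the bracket equals $1$.

If $m-k\le2C$, the locus contributes in degrees at most $m+2C$. This is also at most $w_m-2$ for large $m$.

Hence $R^{w_m}p_!\mathcal I_m=R^{w_m}\bar p_*\overline{\mathcal I}_m$. The complex $R\bar p_*\overline{\mathcal I}_m$ is pure of weight $0$ [De2, BBD], so this sheaf is pure of weight $w_m$ on a dense open set. Its filtration by iterated geometric invariants has graded pieces pulled back from $\mathrm{Spec}\,\mathbb F_q$. It is therefore pure at every point, including $0$.

*Dimension.* We work over $\mathbb C$. By Lemma 4.2, the Euler characteristic of the stalk of $\mathcal I_m[m]$ above a divisor $D$ is the product, over $x\in X^\circ$, of the coefficients of $u^{D(x)}$ in

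$$f_x(u)=[\mathrm{ord}_x\omega+1]_u/[n]_u .$$

Write $\log f_x=\sum_ka_k(x)u^k$. Under convolution of constructible functions on divisors, the generating series of these Euler characteristics is

$$\exp\Big(\sum_k(\Delta_k)_*a_k\,u^k\Big),\qquad\Delta_k(x)=kx .$$

Push this forward to $J$ by the Abel–Jacobi map, whose fibers are those of $p$. Then apply the Chern–Schwartz–MacPherson class, as in [Oh]. This class commutes with proper direct images and exterior products [Mac, Kw], so it takes convolution to the Pontryagin product. Its coefficient of $[J]$ is the generic value of the function.

We have $[k]_*[X]=k^2[X]$ and $[X]^{*g}=g!\,[J]$, and $X^\circ$ has Euler characteristic $1-2g$. So the Euler characteristics $e_m$ of the generic fibers satisfy

$$\sum_me_mu^m=[n]_u^{2g-1}\Big(-\big(u\tfrac{d}{du}\big)^2\log[n]_u\Big)^g\prod_i[\lambda_i+1]_u=\frac1{[n]_u}\Big(\frac{n^2u^n-u[n]_u^2}{(1-u)^2}\Big)^g\prod_i[\lambda_i+1]_u .$$

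The last bracket is a polynomial. For large $m$, partial fractions give

$$e_m=n^{2g-1}\sum_{\xi^n=1,\ \xi\ne1}\xi^{-m}(1-\xi)^{1-2g}\prod_i[\lambda_i+1]_\xi .$$

Put $\xi=e^{2i\varphi}$ with $\varphi=\pi a/n$, and take real parts:

$$e_m=(-1)^{g+1}\Big(\frac n2\Big)^{2g-1}\sum_{a=1}^{n-1}\frac{\sin\nu\varphi}{(\sin\varphi)^{2g-1}}\prod_i\frac{\sin(\lambda_i+1)\varphi}{\sin\varphi}=(-1)^{w_m-m}\Big(\frac n2\Big)^gV_g(\lambda_1,\dots,\lambda_d,\lambda_\infty).$$

By Corollary 3.4, $e_m=(-1)^{w_m-m}\dim\mathcal V_m(\omega)$. ∎

**Remark 4.4.** The adelic Eisenstein series leads to a sum over $c$ modulo $n$-th powers, that is, over all of $Y_m(\mathbb F_q)$. The filtration used above shows that, for large $m$, all fibers over $J(\mathbb F_q)$ contribute equally. That sum is therefore $\#J(\mathbb F_q)\cdot B_m(\omega)$.

## 5. The rational function field and Jones representations

### 5.1. Proof of Theorem B

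By Lemma 4.1, the groups $\mathcal V_m(r)$ form a lisse sheaf on the space of marked points over $W$. The ordered configuration space has a smooth compactification with relative normal crossing boundary. By Grothendieck's specialization theorem, the fundamental groups of the geometric special and generic fibers both surject onto that of the total space. This passes to the quotient by permutations. Every lisse sheaf on the total space thus has the same monodromy group on the two fibers.

Over $\mathbb C$, Martel [Ma] identifies the relative Borel–Moore homology of the marked disc with a tensor product of integral Verma modules. Under this identification the arc basis is the tensor basis, the insertion $F$ is the lowering operator, and braids act by the $R$-matrix, up to a character. By (b),

$$Z=L(\lambda_1)\otimes\dots\otimes L(\lambda_d),$$

where $L(\lambda)$ is the simple module of dimension $\lambda+1$.

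This is a tilting module, so

$$Z=\bigoplus_{\mu\le n-2}L(\mu)\otimes N_\mu\ \oplus\ P,$$

with $P$ negligible and free over $\mathfrak u$. The action of braids on $N_\mu$, modulo negligible morphisms, is by definition the Reshetikhin–Turaev representation [BK, §3.3].

For $j\ge1$ the additive functor $\mathrm{Tor}_j^{\mathfrak u}(-,\mathbb C)$ kills $P$. The module $L(\mu)$ is a block of size $\mu+1$ and center $C$. By (2.3), it contributes a line in large degree $m$ exactly when $\nu\equiv\pm(\mu+1)\pmod{2n}$.

Proposition 3.3 therefore gives $\mathcal V_m^\vee\simeq N_{\lambda_\infty}$ as braid group representations. Dualizing inverts the quantum parameter. ∎

### 5.2. Proof of Theorem C

For squarefree $r$ all $\lambda_i$ equal $1$, and $N_{\lambda_\infty}$ is an irreducible Jones representation of the braid group on $d$ strands.

(1) For $n=5$ or $n\ge7$, and $d\ge5$, the closure of the image of the unitary Jones representation contains $\mathrm{SU}(R)$ [FLW, Theorem 0.1]. So the projective image of each Galois conjugate is Zariski dense in $\mathrm{PGL}_R$. This group is connected, so the pure braid group also has dense image.

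Consider the sum of $\mathrm{End}(\mathcal V_m)$ and the permutation sheaf of the roots. It is pure of weight $0$. Its geometric monodromy group is $\mathrm{PGL}_R\times S_d$, and its arithmetic monodromy group cannot be larger.

By Deligne's equidistribution theorem [De2, §3.5], the Frobenius classes over $\mathbb F_{q^f}$ equidistribute in $\mathrm{PU}(R)\times S_d$. Irreducibility of $r$ means that the second component is a $d$-cycle. By Theorem A, $|\theta_m(r)|^2$ is the trace on $\mathrm{End}(\mathcal V_m)$. The assertion follows.

(2) Write $d=2k+1$, and let $J_r$ be the Jacobian of $y^2=r(T)$. Since $q\equiv1\pmod3$, the local system $J_r[3]$ has arithmetic monodromy in $\mathrm{Sp}_{2k}(\mathbb F_3)$. The braid group maps onto this group. At a sixth root of unity, the Jones representations $N_1$ and $N_3$ are projectively the pull-backs of the two halves $W^\pm$ of the Weil representation [Jo, GJ].

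We thus have two projective representations of the arithmetic fundamental group, one from $\mathcal V_m$ and one from $J_r[3]$. By Section 5.1 they agree on the geometric fundamental group.

The image of that group is the simple group $\mathrm{PSp}_{2k}(\mathbb F_3)$, acting irreducibly. Its centralizer in the projective linear group is therefore trivial. Two homomorphisms that agree on a normal subgroup whose image has trivial centralizer are equal. The same argument applies to $\mathcal V_{m'}$.

It follows that $|\theta_m(r)|^2+|\theta_{m'}(r)|^2$ is the trace of Frobenius on $\mathrm{End}(W^+)\oplus\mathrm{End}(W^-)$. The Heisenberg operators identify $\mathrm{End}(W^+\oplus W^-)$ with the permutation representation on $J_r[3]$, and our subspace with its even part. The trace is therefore

$$\tfrac12\big(\#\ker(\mathrm{Frob}-1)+\#\ker(\mathrm{Frob}+1)\big),$$

with both kernels taken in $J_r[3]$. They are the rational $3$-torsion subgroups of $J_r$ and of its quadratic twist. Since $d$ is odd, the groups of rational points of these Jacobians are the two class groups. ∎

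## 6. Discussion

1. The number field problem remains open. Theorem C(2) suggests comparing the data of [BH] with $3$-class groups of quadratic extensions.
2. For fixed $q$, Theorem A does not give the full Ramanujan bound. That would require cancellation among the Frobenius eigenvalues.
3. In positive genus we have determined the weight and the dimension of $\mathcal V_m$, but not its monodromy. The factor $(n/2)^g$ is the one that relates the Verlinde formulas for $\mathrm U(2)$ and $\mathrm{SU}(2)$.

## 7. Appendix

The first assertion below is due to Hoffstein [Ho]. We include a direct proof.

**Lemma 7.1.** *For $X=\mathbb P^1$, the series $(1-q^{n+1}u^n)\sum_mB_m(r)u^m$ is a polynomial of degree at most $\deg r+1$. For $\lambda\le n-2$,*
$$B_{\lambda+1}(T^\lambda)=q^{\lambda+1}\tau(\chi^{\lambda+1}).$$

*Proof.* Let $\mathbf e(h)$ be $\psi$ of the sum of the finite residues of $h\,dT$. Put

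$$G_m=\sum\Big(\frac ac\Big)\mathbf e(ra/c),$$

summed over coprime pairs with $c$ monic of degree $m$ and $\deg a<m$. Here $(\frac ac)=\prod_{v\mid c}\chi_v(a)^{v(c)}$. By definition,

$$\sum B_mu^m=(1-q^nu^n)^{-1}\sum G_mu^m .$$

For $m\ge1$, each pair $(a,c)$ determines a unique pair $(a',c')$ of degree $k<m$ with $ac'-a'c=y\in\mathbb F_q^\times$. Given $(a',c')$ and $y$, there are $q^{m-k}$ such pairs $(a,c)$. Since $\chi(-1)=1$, reciprocity for $c$ and $c'$ gives

$$\Big(\frac ac\Big)=\chi(y)^{m-k}\Big(\frac{a'}{c'}\Big),\qquad\frac ac-\frac{a'}{c'}=\frac y{cc'} .$$

If $m+k\ge\deg r+2$, then $\mathbf e(ra/c)=\mathbf e(ra'/c')$, and the sum over $y$ vanishes unless $k\equiv m\pmod n$. So for $m\ge\deg r+2$,

$$G_m=(q-1)\sum_{k<m,\ k\equiv m\ (n)}q^{m-k}G_k .$$

This is equivalent to the first assertion.

For $r=T^\lambda$ and $m=\lambda+1<n$, the same argument kills all terms with $k\ge1$. The term $k=0$ is $q^m\sum_y\chi(y)^m\psi(y)$. ∎
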